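# Viscosity-independent exponential mixing for the Burgers equation driven by space-time white noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Burgers equation on an interval, with Dirichlet conditions and additive space-time white noise, mixes exponentially in total variation, with rate and prefactor independent of both the viscosity and the initial condition. A lower bound of the same form holds. We also obtain a global $L^1$-Lipschitz strong Feller estimate and exponential synchronization, again uniformly in the viscosity.

## 1. Introduction

For $0<\nu\le1$ consider

$$du=\big(\nu\,\partial_x^2u+\partial_x(u^2)\big)\,dt+dW\quad\text{on }(0,1),\qquad u(t,0)=u(t,1)=0,\tag{1.1}$$

where $W$ is a cylindrical Wiener process on $L^2=L^2(0,1)$. The equation is well posed and has an invariant measure $\mu_\nu$ [2]. Let $P_t$ be its transition semigroup.

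### Previous results

For $\nu=1$, Da Prato, Debussche and Tubaro [1] proved
$$|P_t\varphi(u)-P_t\varphi(v)|\le Ce^{-ct}\|\varphi\|_\infty\big(1+\|u\|_{L^2}^4+\|v\|_{L^2}^4\big).$$
The following results also concern a fixed viscosity.

- Goldys and Maslowski [3] proved $V$-uniform exponential ergodicity for stochastic Burgers equations.
- De Vecchi, Janák and Priola [4] proved that $P_t\varphi$ is locally $L^2$-Lipschitz for bounded $\varphi$, with a constant containing the factor $\exp(\varepsilon\|u\|_{L^2}^2+\varepsilon\|v\|_{L^2}^2)$.
- Djurdjevac and Rosati [5] proved exponential synchronization, uniformly in the initial data, for the Dirichlet problem with spatially regular noise.

Results uniform in $\nu$ are known for spatially smooth forcing on the torus. Boritchev [6] obtained a uniform *polynomial* mixing rate in a weak metric. Khanin, Zhang and Zhang [7] obtained a uniform contraction exponent for identical *deterministic* kicks. For random forcing, exponential rates are known at $\nu=0$ [8, 9]. To my knowledge, no mixing rate uniform in $\nu$ was known for (1.1).

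### New results

**Theorem 1.** *There are absolute constants $c,C>0$ such that the following hold for every $\nu\in(0,1]$.*

*(a) For all $t\ge0$,*
$$c\,e^{-Ct}\le\sup_{u\in L^2}\|P_t(u,\cdot)-\mu_\nu\|_{TV}\le C\,e^{-ct}.$$

*(b) For all $t\ge1$, $u,v\in L^2$ and bounded Borel $\varphi$,*
$$|P_t\varphi(u)-P_t\varphi(v)|\le Ce^{-ct}\|\varphi\|_\infty\min\{1,\|u-v\|_{L^1}\}.$$

*(c) For $t\ge1$, solutions driven by the same noise satisfy*
$$\mathbb E\sup_{u_0,v_0\in L^2}\|u_t-v_t\|_{L^1}\le Ce^{-ct}.$$

**Corollary 2.** *(i) For $1<p<\infty$, $\|P_t\varphi-\mu_\nu(\varphi)\|_{L^p(\mu_\nu)}\le Ce^{-c(1-1/p)t}\|\varphi\|_{L^p(\mu_\nu)}$.*

*(ii) For the equation on $(0,L)$ with noise $\alpha\,dW$ and $\nu\le\alpha^{2/3}L$, statement (a) holds with $t$ replaced by $\alpha^{2/3}t/L$ in the exponentials.*

Part (i) follows by interpolating between (a) and the trivial $L^1(\mu_\nu)$ bound, as in [1, §3]. For (ii), note that $\alpha^{-2/3}u(\alpha^{-2/3}Lt,Lx)$ solves (1.1) with viscosity $\nu/(\alpha^{2/3}L)$. Thus the equation of [1], posed on $(0,L)$ with $L\ge1$, relaxes in a time of exact order $L$. The linear equation needs order $L^2$.

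### Method

Following Sinai [10], we represent solutions by directed polymers. Section 3 bounds the fluctuations of their free energy uniformly in $\nu$. The combination of shear invariance and concentration in Step 3 of that section is adapted from [11, 12, 13], which treat semi-discrete models at zero temperature without walls.

Sections 4 and 5 use Cameron–Martin shifts to push perturbations out of the interval. Loss of mass at the boundary is also the mechanism in [5], where viscosity causes it.

Section 6 proves an inequality of asymptotic strong Feller type [14] at every small time scale. Iterating it over scales gives a true strong Feller estimate.

Throughout, $c,C$ denote positive absolute constants. Statements about fixed times hold almost surely and are integrated in time by Fubini's theorem. We write $\operatorname{osc}$ for the oscillation of a function and $\operatorname{var}$ for its total variation.

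## 2. Polymers

Extend the white noise $W$ to $\mathbb R_+\times\mathbb R$. For a path $\gamma:[s,t]\to\mathbb R$ set $B(\gamma)=\int_s^t\int_0^{\gamma_r}W(dr\,dx)$, with an oriented inner integral. Then
$$\mathbb E\,(B(\gamma)-B(\gamma'))^2=\int_s^t|\gamma_r-\gamma'_r|\,dr.\tag{2.1}$$

We use the following notation.

- $p_\tau(x)=(4\pi\nu\tau)^{-1/2}e^{-x^2/(4\nu\tau)}$.
- $\beta$ is the corresponding Brownian bridge from $0$ to $0$ on $[s,t]$, independent of $W$, with expectation $\mathbf E$.
- $\ell_{y,x}$ is the affine path from $y$ to $x$.
- $\rho(x)=\operatorname{dist}(x,2\mathbb Z)$, and $\iota$ ranges over the maps $y\mapsto2k\pm y$, $k\in\mathbb Z$.

For $x,y\in[0,1]$ define $Z$ and $R$ by
$$Z_{s,t}(y,x)=\sum_\iota p_{t-s}(x-\iota y)\,\mathbf E\,e^{B(\rho(\ell_{\iota y,x}+\beta))/\nu}=p_{t-s}(x-y)\,e^{R_{s,t}(y,x)/\nu}.\tag{2.2}$$
The normalized weights in (2.2) define a law for the path $\gamma=\rho(\ell_{\iota y,x}+\beta)$. We denote its expectation by $\langle\cdot\rangle_{y,x}$.

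The kernel $Z$ is positive and continuous (Step 1 below gives the required domination). It satisfies the Chapman–Kolmogorov equation by the Markov property of reflected Brownian motion. For $h_0\in C[0,1]$ put
$$h_t(x)=\nu\log\int_0^1e^{h_0(y)/\nu}Z_{0,t}(y,x)\,dy.\tag{2.3}$$
For every $h_0$,
$$\operatorname{osc}h_t\le\frac1{4(t-s)}+\operatorname{osc}R_{s,t}.\tag{2.4}$$

**Cole–Hopf formula.** If $h_0'=u_0\in L^2$, then $u_t=\partial_xh_t$ solves (1.1). For noise truncated to finitely many sine modes, this is the classical Cole–Hopf and Feynman–Kac formula for $dZ=\nu Z_{xx}dt+\nu^{-1}Z\circ dB$ with Neumann conditions. As the truncation is removed, (2.2) converges in $L^2(\mathbb P)$. The solution of (1.1) converges too, since it depends continuously on the stochastic convolution [2]. By continuity in $u_0$, the identity holds for all $u_0$ simultaneously.

**Total positivity.** All minors $\det Z_{s,t}(y_i,x_j)$ with increasing $(y_i)$ and $(x_j)$ are nonnegative. To see this, replace $\gamma$ inside $B$ by a piecewise constant approximation. The kernel becomes a composition of positive multipliers and Neumann heat kernels, which are totally positive by the Karlin–McGregor theorem [15]. Then pass to the limit using (2.1).

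Let $\mathsf P_{t,z}$ be the path law obtained by sampling $y$ with density proportional to $e^{h_0(y)/\nu}Z_{0,t}(y,z)$ and then sampling $\gamma$ from $\langle\cdot\rangle_{y,z}$. Write $\mathsf E_{t,z}$ for its expectation. The density of $\gamma_s$ is proportional to $e^{h_s(x)/\nu}Z_{s,t}(x,z)$. Given $\gamma_s=x$, the earlier part of the path has law $\mathsf P_{s,x}$. Total positivity has two consequences.

**(TP1)** If $f_z$ is the density of $\gamma_s$ under $\mathsf P_{t,z}$ and $y<y'$, then $f_z(y)/f_z(y')$ is nonincreasing in $z$.

**(TP2)** If $f$ is bounded and monotone on each of $[0,b]$ and $(b,1]$, then $H(z)=\mathsf E_{t,z}f(\gamma_s)$ satisfies $\operatorname{var}H\le6\sup|H|$.

For (TP2), recall that totally positive kernels do not increase the number of sign changes [16, Ch. 5]. Hence $H$ crosses each level at most three times, and we integrate over the levels.

**The linearized flow.** By (TP1), the function $z\mapsto\mathsf P_{t,z}(\gamma_s>a)$ is nondecreasing. Let $J_{s,t}(a,dz)$ be its Stieltjes measure on $[0,1]$, which has mass at most $1$. Set $J_{s,s}(a,\cdot)=\delta_a$. Conditioning on $\gamma_r$ gives
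$$J_{s,t}(a,\cdot)=\int J_{s,r}(a,db)\,J_{r,t}(b,\cdot),\qquad s<r<t.\tag{2.5}$$
The kernel $J_{r,t}$ depends only on $h_r$ and the noise in $[r,t]$.

Let $h_0^\theta=h_0+\theta k$, with $k$ continuous and of bounded variation. By (2.3), $\partial_\theta h^\theta_t(z)=\mathsf E^\theta_{t,z}k(\gamma_0)$. Therefore, as measures in $z$,
$$d(h_t^1-h_t^0)=\int_0^1d\theta\int dk(a)\,J^\theta_{0,t}(a,\cdot).\tag{2.6}$$

## 3. Free-energy estimates

For random variables write $\|X\|=\sup_{p\ge1}\|X\|_{L^p}/p$. This is equivalent to the subexponential Orlicz norm. In particular, taking a maximum of $n\ge2$ variables costs a factor at most $C\log n$.

For $0<\tau\le1$ define the energy, length and speed scales
$$\epsilon_\tau=\max(\tau,\nu),\qquad r_\tau=\sqrt{\tau\epsilon_\tau},\qquad\vartheta_\tau=\epsilon_\tau/r_\tau.$$
Note that $\tau\le r_\tau\le\sqrt\tau$, that $\vartheta_\tau\le\tau^{-1/2}$, and that $\vartheta_\tau$ is nonincreasing.

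We also use the model on the whole line, obtained by deleting $\rho$ and the sum over $\iota$ in (2.2). On the time interval $[0,\tau]$ put
$$\mathcal R(\ell)=\nu\log\mathbf E\,e^{B(\ell+\beta)/\nu},\qquad m(\tau)=\mathbb E\,\mathcal R(0).$$
On the line, $R(y,x)=\mathcal R(\ell_{y,x})$. By (2.1), the law of the process $\beta\mapsto B(\ell+\beta)-B(\ell)$ does not depend on the continuous path $\ell$. We call this *shear invariance*.

**Proposition 3.** *There is an absolute $\tau_*\in(0,1/3]$ such that, for $\tau\le\tau_*$, $R=R_{0,\tau}$ and all $y_0,x_0$,*
$$\Big\|\sup_{|y-y_0|,\,|x-x_0|\le r_\tau}\big|R(y,x)-B(\ell_{y_0,x_0})-m(\tau)\big|\Big\|\le C\epsilon_\tau.\tag{3.1}$$
*Consequently, for each $(y_0,x_0)$ there is a random variable $X\ge1$ with $\|X\|\le C$ such that, for all $y,x$,*
$$|R(y,x)-R(y_0,x_0)|\le X\big(\epsilon_\tau+\vartheta_\tau(|y-y_0|+|x-x_0|)\big).\tag{3.2}$$
*Both statements hold on $[0,1]$ and on the line.*

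**Proof.** We first check that (3.1) implies (3.2). On a box at distance about $nr_\tau$ from $(y_0,x_0)$, the supremum of $|R-R(y_0,x_0)|$ has norm at most $C\epsilon_\tau\sqrt{1+n}$, by (3.1) and (2.1). A union bound gives $\mathbb P(X>\lambda)\le\sum_{n\ge1}Cn\,e^{-c\lambda\sqrt n}$, which suffices.

For $y,x\in[0,1]$ let $e_\iota=\big((x-\iota y)^2-(x-y)^2\big)^{1/2}$. The path $\rho(\ell_{\iota y,x})-\ell_{y,x}$ vanishes at both ends and has Dirichlet integral $e_\iota^2/\tau$. Hence
$$\|\rho(\ell_{\iota y,x})-\ell_{y,x}\|_\infty\le e_\iota.\tag{3.3}$$
If $\iota y=2k\pm y$ with $|k|\ge2$, then $e_\iota^2\ge k^2/2$. So for any constants $c,C$,
$$\sum_\iota\exp\big(-c\,e_\iota^2/w^2+C\,e_\iota/w\big)\le C'\qquad(0<w\le1).\tag{3.4}$$
This remains true if each $e_\iota$ is evaluated at a different point $(y,x)$.

**Step 1. For $\tau\le\min(K\nu,1)$, (3.1) holds with a constant $C_K$.**

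Let $B_0=B(\ell_{y_0,x_0})$ and $w=\sqrt{\nu\tau}$. For fixed $\iota$ and $\beta$, consider the Gaussian field
$$G_\iota(y,x)=B(\rho(\ell_{\iota y,x}+\beta))-B_0.$$
Its increments have variance at most $\tau(|y-y'|+|x-x'|)$. By Dudley's inequality, its oscillation on the box is subgaussian at scale $C\sqrt{\tau r_\tau}\le C_K\nu$. Let $e_\iota^*$ be the minimum of $e_\iota$ on the box. At the minimizing point, $G_\iota$ has variance at most $\tau(\|\beta\|_\infty+e_\iota^*+r_\tau)$. By Cauchy–Schwarz and (3.4),
$$\mathbb E\sup e^{(R-B_0)/\nu}\le C_K\sum_\iota e^{-(e^*_\iota)^2/(4w^2)}\,\mathbf E\,e^{C_K(\|\beta\|_\infty+e_\iota^*)/w}\le C_K.$$
Conversely, Jensen's inequality gives $R-B_0\ge-\mathbf E\sup|G_{\rm id}|$, and the right side has norm at most $C_K\nu$. The same argument works on the line. It also shows $|m(\tau)|\le C_K\nu$.

**Step 2. Reduction to pointwise estimates.**

On either domain, suppose that for all $\nu\le\tau\le\tau_*$, $0<s<\tau$ and $y,x$,
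$$\|R(y,x)-B(\ell_{y,x})-m(\tau)\|\le C\tau,\qquad\big\|\nu\log\langle e^{2|\gamma_s-\ell_{y,x}(s)|/\nu}\rangle_{y,x}\big\|\le C\tau.\tag{3.5}$$
We deduce (3.1). Let $\tau A(\tau)$ be the supremum over $(y_0,x_0)$ of the left side of (3.1). Let $K\ge3$ and $\sigma=\tau/K\ge\nu$, and assume $A(\sigma)\le K$.

Choose $O(K^2)$ points $(y_*,x_*)$ of the box so that every $(y,x)$ in the box is within $\sigma$ of one of them in each coordinate. Let $\ell=\ell_{y_*,x_*}$, with slope $\dot\ell$. By Chapman–Kolmogorov,
$$\frac{Z_{0,\tau}(y,x)}{Z_{0,\tau}(y_*,x_*)}=\Big\langle\frac{Z_{0,\sigma}(y,\gamma_\sigma)}{Z_{0,\sigma}(y_*,\gamma_\sigma)}\cdot\frac{Z_{\tau-\sigma,\tau}(\gamma_{\tau-\sigma},x)}{Z_{\tau-\sigma,\tau}(\gamma_{\tau-\sigma},x_*)}\Big\rangle_{y_*,x_*}.$$
Put
$$Y=\sup_{w,\ |x-x_*|\le\sigma}\Big(|R_{\tau-\sigma,\tau}(w,x)-R_{\tau-\sigma,\tau}(w,x_*)|-\tfrac12|w-\ell(\tau-\sigma)|\Big)_+.$$
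Splitting the range of $w$ into intervals of length $\sigma$ gives
$$\mathbb P(Y>\lambda)\le\sum_{j\ge0}Ce^{-c(\lambda+j\sigma)/(K\sigma)}\le CKe^{-c\lambda/\tau}.$$
Hence $\|Y\|\le C\tau\log K$.

Expanding the Gaussian factor shows that $\nu\log$ of the second ratio in the bracket differs from $-\dot\ell(x-x_*)/2$ by at most $|\gamma_{\tau-\sigma}-\ell(\tau-\sigma)|+\sigma+Y$. The first ratio is treated likewise, with $+\dot\ell(y-y_*)/2$ and a variable $Y'$. The two linear terms add up to $\nu\log[p_\tau(x-y)/p_\tau(x_*-y_*)]$, with error at most $\sigma$. Therefore
$$|R(y,x)-R(y_*,x_*)|\le3\sigma+Y+Y'+\nu\log\big\langle e^{(|\gamma_\sigma-\ell(\sigma)|+|\gamma_{\tau-\sigma}-\ell(\tau-\sigma)|)/\nu}\big\rangle_{y_*,x_*}.$$
Apply Cauchy–Schwarz and (3.5), and take the maximum over the $O(K^2)$ points. This gives $A(\tau)\le C\log^2K\le K$ whenever $K\ge K_0$, an absolute constant.

By Step 1 we may also assume $A(\nu)\le K_0$. Every $\tau\ge K_0\nu$ equals $K^n\nu$ for some $K\in[K_0,K_0^2]$, so induction gives $A(\tau)\le K_0^2$. Step 1 covers $\tau\le K_0\nu$.

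**Step 3. The line.**

Let $\nu\le\tau\le1$ and $p\ge4$. Write $\langle\cdot\rangle=\langle\cdot\rangle_{0,0}$ and
$$S=p\tau+\|\mathcal R(0)-m(\tau)\|_{L^p},$$
which is finite by Step 1. For $s<t$ let $k_{s,t}(r)=\operatorname{Cov}(\beta_r,\beta_t-\beta_s)/\nu$, so that $|k_{s,t}|\le2(t-s)$. For $\Phi\ge0$, the Cameron–Martin formula gives
$$\mathbf E\big[e^{\lambda(\beta_t-\beta_s)/\nu}\Phi(\beta)\big]\le e^{\lambda^2(t-s)/\nu}\,\mathbf E\,\Phi(\beta+\lambda k_{s,t}).\tag{3.6}$$
Thus, for $\lambda>0$,
$$0\le\nu\log\langle e^{\lambda|\beta_t-\beta_s|/\nu}\rangle\le\nu+\lambda^2(t-s)+\sum_\pm|\mathcal R(\pm\lambda k_{s,t})-\mathcal R(0)|.$$
By shear invariance, the last sum has $L^p$ norm at most $4S+C\sqrt{p\tau\lambda(t-s)}$. Hence
$$\big\|\nu\log\langle e^{\lambda|\beta_t-\beta_s|/\nu}\rangle\big\|_{L^p}\le C\big(S+\lambda^2(t-s)\big).\tag{3.7}$$
For $F\ge0$ we have $\langle F^4\rangle^{1/4}\le C\nu+\nu\log\langle e^{F/\nu}\rangle$. Taking $\lambda^2=S/(t-s)$ gives
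$$\big\|\langle|\beta_t-\beta_s|^4\rangle^{1/4}\big\|_{L^p}\le C\sqrt{S(t-s)}.\tag{3.8}$$

The Malliavin derivative of $\mathcal R(0)$ at $(t,x)$ is $\langle1_{0<x<\beta_t}-1_{\beta_t<x<0}\rangle$. Its squared $L^2(dt\,dx)$ norm is at most $\int_0^\tau\langle|\beta_t|\rangle dt$. The Gaussian inequality $\|F-\mathbb EF\|_{L^p}\le C\sqrt p\,\big\||DF|\big\|_{L^p}$ (see [17]) and (3.8) yield
$$S\le p\tau+C\sqrt p\,\tau^{3/4}S^{1/4},\qquad\text{so}\qquad S\le Cp\tau.$$
With (3.7) and shear invariance, this proves (3.5) on the line. So (3.1) and (3.2) hold there for all $\tau\le1$. We record two consequences.

*Tubes.* By (3.8) and Kolmogorov's criterion under the law $\mathbb E\langle\cdot\rangle$, we have $\mathbb E\langle\|\beta\|_\infty\rangle\le C\tau$. Define
$$\mathcal R^M(\ell)=\nu\log\mathbf E\big[e^{B(\ell+\beta)/\nu};\ \|\beta\|_\infty\le M\tau\big].$$
Fix an absolute $M\ge1$ so large that $|\mathcal R^M(0)-m(\tau)|\le C\tau$ with probability at least $1/2$. The variable $\mathcal R^M(0)$ is $\sqrt M\tau$-Lipschitz under $L^2$ shifts of the noise. Gaussian concentration and shear invariance give
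$$\|\mathcal R^M(\ell)-B(\ell)-m(\tau)\|\le C\tau.\tag{3.9}$$

*Near-additivity.* With $\xi\sim N(0,\nu\tau)$,
$$e^{R_{0,2\tau}(0,0)/\nu}=\mathbf E\,e^{(R_{0,\tau}(0,\xi)+R_{\tau,2\tau}(\xi,0))/\nu}.$$
By (3.2), $R_{0,2\tau}(0,0)\le R_{0,\tau}(0,0)+R_{\tau,2\tau}(0,0)+CX^2\tau$ with $\|X\|\le C$. Therefore
$$m(2\tau)\le2m(\tau)+C\tau.\tag{3.10}$$

**Step 4. Upper tails on $[0,1]$.**

Fix a continuous path $\ell'$. Let $G_0(\beta)=B(\rho(\ell'+\beta))-B(\rho(\ell'))$ and $G_1(\beta)=B(\beta)$. We claim that for $0<\alpha\le1$,
$$\mathbb E\big(\mathbf Ee^{G_0/\nu}\big)^\alpha\le\mathbb E\big(\mathbf Ee^{G_1/\nu}\big)^\alpha.\tag{3.11}$$
This follows by the usual Slepian–Kahane interpolation. Let $\Gamma$ be the covariance of $G_1$ minus that of $G_0$. Since $\rho$ is $1$-Lipschitz, (2.1) gives $\Gamma(\beta,\beta)\ge0$ and $2\Gamma(\beta,\beta')\le\Gamma(\beta,\beta)+\Gamma(\beta',\beta')$. Take independent copies of the two fields and put $\mathcal Z_t=\mathbf Ee^{(\sqrt{1-t}\,G_0+\sqrt t\,G_1)/\nu}$. Gaussian integration by parts gives
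$$\frac d{dt}\mathbb E\mathcal Z_t^\alpha=\frac\alpha{2\nu^2}\,\mathbb E\Big[\mathcal Z_t^\alpha\big\langle\Gamma(\beta,\beta)-(1-\alpha)\Gamma(\beta,\beta')\big\rangle_t\Big]\ge0,$$
where $\beta,\beta'$ are independent samples from the associated Gibbs measure. This proves (3.11).

Now let $\tau\ge\nu$, $\ell=\ell_{y,x}$ and
$$R^+=R(y,x)+\nu\log\langle e^{2|\gamma_s-\ell(s)|/\nu}\rangle_{y,x}\ \ge R(y,x).$$
Write $\ell'=\ell_{\iota y,x}\pm2k_{0,s}$. By (3.3) and (3.6),
$$e^{R^+/\nu}\le\sum_{\iota,\pm}e^{(-e_\iota^2/(4\tau)+2e_\iota+4\tau)/\nu}\,\mathbf E\,e^{B(\rho(\ell'+\beta))/\nu}.$$
Moreover, $B(\rho(\ell'))-B(\ell)$ has variance at most $\tau(e_\iota+4\tau)$.

Raise the last display to the power $c_0\nu/\tau\le1/2$, with $c_0$ a small absolute constant, and use subadditivity of this power. Cauchy–Schwarz, (3.11), Step 3 and (3.4) give
$$\mathbb E\,e^{c_0(R^+-B(\ell)-m(\tau))/\tau}\le C\sum_\iota e^{-ce_\iota^2/\tau^2+Ce_\iota/\tau}\le C.\tag{3.12}$$

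**Step 5. Lower tails on $[0,1]$.**

Put $\tau_*=1/(2M+1)$ and
$$d(\tau)=\sup_{y,x}\big\|\big(B(\ell_{y,x})+m(\tau)-R(y,x)\big)_+\big\|.$$
Let $\tau=4\sigma\le\tau_*$ with $\sigma\ge\nu$. Choose two intervals of length $\sqrt{\nu\tau}$ in $[M\tau,1-M\tau]$, lying within $C\tau$ of $\ell_{y,x}(\sigma)$ and $\ell_{y,x}(3\sigma)$ respectively. On their product, the joint density of $\ell_{y,x}+\beta$ at times $\sigma$ and $3\sigma$ is at least $c(\nu\tau)^{-1}e^{-C\tau/\nu}$. Chapman–Kolmogorov and Jensen's inequality give
$$R(y,x)\ge-C\tau+\operatorname*{avg}_{w_1,w_2}\big[R_{0,\sigma}(y,w_1)+R_{\sigma,3\sigma}(w_1,w_2)+R_{3\sigma,\tau}(w_2,x)\big],$$
where the average is over that product.

The middle term is at least $\mathcal R^M(\ell_{w_1,w_2})$, because the tube stays in $[0,1]$. The value of $B$ on the broken line through $y,w_1,w_2,x$ differs from $B(\ell_{y,x})$ by a Gaussian of variance at most $C\tau^2$. By (3.10), $m(\tau)\le m(2\sigma)+2m(\sigma)+C\tau$. Using (3.9), we conclude that
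$$d(4\sigma)\le2d(\sigma)+C\sigma.$$
Step 1 gives $d\le C\nu$ on $[\nu,4\nu]$. Hence $d(\tau)\le C\tau$ for $\nu\le\tau\le\tau_*$.

Since $R\le R^+$, this bound and (3.12) give both estimates in (3.5). Step 2 completes the proof. ∎

## 4. Shifting the noise

For deterministic $g\in L^2(dt\,dx)$, a superscript $g$ means that $W$ is replaced by $W+g\,dt\,dx$. By the Cameron–Martin formula and Cauchy–Schwarz,
$$(\mathbb E^g\zeta)^2\le e^{\|g\|_{L^2}^2}\,\mathbb E\zeta\qquad\text{for }0\le\zeta\le1.\tag{4.1}$$

**Lemma 4.** *Let $\tau\le\tau_*$ and $y_0,z_0\in[0,1]$. Put $E_s=\epsilon_\tau+\vartheta_s(|y-y_0|+|z-z_0|)$. Paths are defined on $[0,\tau]$.*

*(i) For each $s\in(0,\tau/2]$ there is $\Xi_s\ge0$ with $\mathbb E\Xi_s\le C$ such that, for all $y,z\in[0,1]$ and $\lambda\ge0$,*
$$\nu\log\langle e^{\lambda|\gamma_s-\ell_{y,z}(s)|/\nu}\rangle_{y,z}\le2s\lambda^2+\Xi_sE_s.$$

*(ii) Let $\delta\le\tau/4$, let $V_s$ be deterministic $\lambda$-Lipschitz functions, and set*
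$$g(s,x)=\delta^{-1}1_{[\delta,2\delta]}(s)\,V_s'(x),\qquad U(\gamma)=\delta^{-1}\int_\delta^{2\delta}V_s(\gamma_s)\,ds.$$
*The shift $g$ reweights paths by a constant multiple of $e^{U/\nu}$. There is $\Xi\ge0$ with $\mathbb E\Xi\le C$ such that, for all $y,z$,*
$$\big|R^g(y,z)-R(y,z)-U(\ell_{y,z})+U(0)\big|\le4\delta\lambda^2+\Xi E_\delta.$$

**Proof.** (i) The law of $\gamma_s$ is the Gaussian with mean $\bar x=\ell_{y,z}(s)$ and variance $2\nu s(1-s/\tau)$, restricted to $[0,1]$ and reweighted by $e^{(R_{0,s}(y,x)+R_{s,\tau}(x,z))/\nu}$.

Apply (3.2) at $(y_0,\ell_{y_0,z_0}(s))$ and at $(\ell_{y_0,z_0}(s),z_0)$. The sum of the two $R$ terms differs from a constant by at most $X(E_s+\vartheta_s|x-\bar x|)$, where $X\ge1$ and $\|X\|\le C$. To bound the normalizing integral from below, restrict it to $[0,1]\cap[\bar x-r_s,\bar x+r_s]$, which has Gaussian mass at least $c$. The quantity in (i) is then at most
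$$s(\lambda+X\vartheta_s)^2+2XE_s+X\epsilon_s+C\nu.$$
Since $s\vartheta_s^2=\epsilon_s$, we can take $\Xi_s=CX^2$.

(ii) The shift adds $U(\gamma)-U(0)$ to $B(\gamma)$. The quantity to be bounded is therefore $|\nu\log\langle e^{(U(\gamma)-U(\ell_{y,z}))/\nu}\rangle_{y,z}|$. By the Jensen and Hölder inequalities, it is at most the average over $s\in[\delta,2\delta]$ of the quantity in (i). ∎

**Lemma 5.** *Let $\eta=1/100$. There are absolute constants $\tau_0\le\min(\tau_*,10^{-3})$ and $\kappa>0$ such that, for every $10$-Lipschitz function $V$ on $[0,1]$, the event*
$$\mathcal E_V=\Big\{\operatorname*{osc}_{(y,z)\in[0,1]^2}\big(\tau_0R_{0,\tau_0}(y,z)-V(y)\big)\le\eta\Big\}$$
*has probability at least $\kappa$.*

**Proof.** Use Lemma 4(ii) with $V_s=V/\tau$, $\lambda=10/\tau$ and $\delta=\tau^{3/2}$. Then
$$|U(\ell_{y,z})-V(y)/\tau|\le20\tau^{-1/2},\qquad4\delta\lambda^2=400\tau^{-1/2},\qquad E_\delta\le3\tau^{-3/4}.$$
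By (3.2), $\mathbb E\operatorname{osc}R\le C\tau^{-1/2}$. Hence $\mathbb E\operatorname{osc}(\tau R^g-V)\le C\tau^{1/4}$. Fix $\tau=\tau_0$ so small that this is at most $\eta/2$. Since $\|g\|_{L^2}^2\le100\tau_0^{-7/2}$, the claim follows from (4.1). ∎

## 5. Contraction, synchronization and the lower bound

**Proposition 6.** *For all $h_0\in C[0,1]$, $a\in[0,1]$ and $t\ge0$, we have $\mathbb E\,J_{0,t}(a,[0,1])\le Ce^{-ct}$.*

**Proof.** Suppose first that $\operatorname{osc}(\tau_0h_0)\le1/2$ and $a\le1/2$. Take $V(y)=10y$. On $\mathcal E_V$, the density of $\gamma_0$ under $\mathsf P_{\tau_0,0}$ has the form $\exp((10y+\psi(y))/(\tau_0\nu))$ with $\operatorname{osc}\psi\le1$. It is larger at $y+1/2$ than at $y$. So $\mathsf P_{\tau_0,0}(\gamma_0>a)\ge1/2$, and $J_{0,\tau_0}(a,[0,1])\le1/2$. For $a\ge1/2$ use $V(y)=-10y$ and $\mathsf P_{\tau_0,1}$. In both cases, $\mathbb EJ_{0,\tau_0}(a,[0,1])\le1-\kappa/2$.

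For arbitrary $h_0$, (2.4) gives $\operatorname{osc}(\tau_0h_{\tau_0})\le1/2$ on $\mathcal E_0$. By (2.5) and the Markov property, $\mathbb EJ_{0,2\tau_0}(a,[0,1])\le1-\kappa^2/2$. Now iterate. ∎

By (2.6), any two solutions of (2.3) with deterministic initial data satisfy
$$\mathbb E\operatorname{var}(h_t^1-h_t^0)\le Ce^{-ct}\operatorname{var}(h_0^1-h_0^0).\tag{5.1}$$

**Proof of Theorem 1(c).** Let $h^-_t=\nu\log Z_{0,t}(0,\cdot)$ and $h_t^+=\nu\log Z_{0,t}(1,\cdot)$. By total positivity, $h_t-h_t^-$ and $h_t^+-h_t$ are nondecreasing for every $h_0$. Hence
$$\sup_{u_0,v_0}\|u_t-v_t\|_{L^1}\le2\operatorname{var}(h_t^+-h_t^-).$$
At time $\tau_*$ this variation is at most $1/(2\tau_*)+2\operatorname{osc}R_{0,\tau_*}$, whose mean is bounded by (3.2). Apply (5.1) conditionally from time $\tau_*$. ∎

**Proof of the lower bound in Theorem 1(a).** Let $\mathcal H$ be the set of continuous $h$ such that $\operatorname{osc}(\tau_0h-f)\le\eta$ for some $1$-Lipschitz $f$. Let $h_0\in\mathcal H$ and $a\in[1/3,2/3]$, and take $V(y)=|y-1/2|-f(y)$.

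On $\mathcal E_V$ we have $h_{\tau_0}\in\mathcal H$. Indeed, replacing $\tau_0R$ by $V$ in (2.3) makes $\tau_0h_{\tau_0}$ a $\frac12$-Lipschitz function, and changes it by a function of oscillation at most $\eta$.

On the same event, $\tau_0\nu$ times the log-density of $\gamma_0$ under $\mathsf P_{\tau_0,2/3}$ equals
$$|y-\tfrac12|-\tfrac14(y-\tfrac23)^2$$
up to a function of oscillation at most $2\eta$. The displayed function is at most $0.39$ on $[0,2/3]$ and at least $0.46$ on $[0.99,1]$. Thus
$$\mathsf P_{\tau_0,2/3}(\gamma_0\le a)\le100\,e^{-0.05/\tau_0}\le\tfrac14.$$
Symmetrically, $\mathsf P_{\tau_0,1/3}(\gamma_0>a)\le1/4$. So $J_{0,\tau_0}(a,[1/3,2/3])\ge1/2$ on $\mathcal E_V$. Iterating with (2.5) gives $\mathbb EJ_{0,t}(a,[0,1])\ge ce^{-Ct}$.

Take $u_0\equiv0$ and $v_0\equiv1$. The functions $h_0^\theta(x)=\theta x$ belong to $\mathcal H$, so (2.6) gives
$$\mathbb E\int_0^1(v_t-u_t)\,dx\ge ce^{-Ct}.$$
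For $t\ge\tau_*$, the variables $\int u_t\,dx$ and $\int v_t\,dx$ have second moments at most $C$, by (2.4) and (3.2). By Cauchy–Schwarz, the left side is at most $C\|P_t(u_0,\cdot)-P_t(v_0,\cdot)\|_{TV}^{1/2}$. This proves the bound for $t\ge\tau_*$. Smaller times follow by monotonicity of the total variation distance. ∎

## 6. A strong Feller estimate uniform in the viscosity

**Proposition 7.** *For bounded Borel $\varphi$, $\ |P_1\varphi(u)-P_1\varphi(v)|\le C\|\varphi\|_\infty\|u-v\|_{L^1}$.*

The idea is to create a shock by a cheap shift of the noise. In the shock, a point perturbation of the initial data merges with a spread-out perturbation of the noise. The latter can be integrated by parts.

In this section $\tau$ is small, $r=r_\tau$, $\epsilon=\epsilon_\tau$ and $R=R_{0,\tau}$. The symbol $o(1)$ refers to $\tau\to0$, uniformly in $\nu$ and all other parameters.

Extend $h$ and $R$ to real arguments by composing with $\rho$. By (3.4), $p_\tau(x-y)\le\sum_\iota p_\tau(x-\iota y)\le Cp_\tau(x-y)$ on $[0,1]^2$. Hence, for every $x\in\mathbb R$,
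$$e^{h_\tau(x)/\nu}\le\int_{\mathbb R}p_\tau(x-y)\,e^{(h_0(y)+R(y,x))/\nu}\,dy\le Ce^{h_\tau(x)/\nu}.\tag{6.1}$$
Estimate (3.2) remains valid for the extension.

### 6.1 Approximate convexity

For $D\ge2$, call $h$ **$D$-convex at $x_0$** if there is $q\in\mathbb R$ with
$$\max_{|y-x_0|\le Dr}\big(h(y)-qy\big)\le\min_{9Dr\le|y-x_0|\le10Dr}\big(h(y)-qy\big)+C_0D^2\epsilon.$$
The absolute constant $C_0$ is fixed by the next lemma, which is a substitute for Oleinik's one-sided inequality.

**Lemma 8.** *For every $h_0$ and $x_0$, the function $h_\tau$ is $D$-convex at $x_0$ with probability at least $1-Ce^{-cD}$.*

**Proof.** In this proof and the next, measure lengths in units of $r$, and measure $h,R,\nu$ in units of $\epsilon$. Since $r^2/\tau=\epsilon$, this amounts to setting $r=\epsilon=\tau=1$, with $\nu\le1$.

Translate so that $x_0=0$. Let $w$ be the median of the probability measure on $\mathbb R$ proportional to $e^{(h_0(y)-y^2/4)/\nu}dy$. Let $Q_\pm$ be this measure conditioned on $\pm(y-w)>0$, and put
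$$\Lambda_\pm(\lambda)=\nu\log\int e^{\lambda|y-w|/\nu}\,dQ_\pm,\qquad\alpha_\pm=\Lambda_\pm(D)\ge0.$$
By convexity, $\Lambda_\pm(4D)\ge4\alpha_\pm$.

Use (3.2) at $(w,0)$, on the event $X\le D/2$. For $|x|\le10D$ it gives
$$|R(y,x)-R(w,0)|\le\tfrac12D|y-w|+6D^2.$$
By (6.1), for a suitable constant, the function $f(x)=h_\tau(x)-xw/2-\text{const}$ satisfies
$$f(x)\le\max(\alpha_+,\alpha_-)+CD^2\quad(|x|\le D),$$
$$f(x)\ge4\alpha_\pm-CD^2\quad(\pm x\in[9D,10D]).$$
Suppose $\alpha_+\ge\alpha_-$; the other case is symmetric. Up to errors $CD^2$, the function $f(x)-\alpha_+x/(4D)$ is at most $\frac54\alpha_+$ on the middle interval, at least $\frac32\alpha_+$ on the right interval, and at least $\frac94\alpha_+$ on the left interval. ∎

**Lemma 9.** *Let $a\in[0,1]$, and let $h_0$ be $D$-convex at a point $x_0$ with $|x_0-a|\le r$. There is a deterministic $z_1=z_1(h_0,a)$ such that*
$$\mathbb E\,J_{0,\tau}\big(a,\{z:|z-z_1|>C_1Dr\}\big)\le Ce^{-cD},$$
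*where $C_1$ is absolute.*

**Proof.** In the rescaled units the domain is $[0,L]$. Let $Q_z$ be the probability measure on $\mathbb R$ proportional to $e^{(h_0(y)-(z-y)^2/4)/\nu}dy$. By symmetry, $Q_0$ and $Q_L$ have medians $0$ and $L$. So there is $z_1\in[0,L]$ such that $Q=Q_{z_1}$ has median $a$. We claim that
$$Q\big(\pm(y-a)\ge D/2\big)\ge e^{-CD^2/\nu}.\tag{6.2}$$

This is clear if $Q(|y-x_0|\le D)\le1/4$, so suppose otherwise. For $|y-x_0|\le10D$, $\nu$ times the log-density of $Q$ equals $h_0(y)-qy+q'y+\text{const}+O(D^2)$ for some $q'$. By $D$-convexity, the interval $x_0+\operatorname{sign}(q')[9D,10D]$ has mass at least $\frac18e^{(8|q'|D-CD^2)/\nu}$. Hence $|q'|\le CD$. Using $D$-convexity again, both intervals $x_0\pm[9D,10D]$ have mass at least $e^{-CD^2/\nu}$. This proves (6.2).

Let $z=z_1+C_1D$. If $z\ge L$, there is no mass to its right. Otherwise use (3.2) at $(a,z)$, on the event $X\le D$. The function
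$$F(y)=\exp\Big(\big[\tfrac12C_1D(y-a)+R(y,z)-R(a,z)\big]/\nu\Big)$$
is at most $e^{D/\nu}$ for $y\le a$. For $y\ge a+D/2$ it is at least $\exp([(C_1/2-1)D^2/2-D]/\nu)$. For $C_1$ large, (6.1) and (6.2) give
$$J_{0,\tau}(a,(z,L])\le\mathsf P_{\tau,z}(\gamma_0\le a)\le C\,\frac{\int_{y\le a}F\,dQ}{\int F\,dQ}\le Ce^{-D}.$$
The left side is treated symmetrically. ∎

We return to the original units and fix
$$D=(\log\log(1/\tau))^2.$$
Call a pair $(h,a)$ **good** if $h$ is $D$-convex at some point within $r$ of $a$, and is $12D$-convex at both $0$ and $1$.

**Lemma 10.** *For all $h_0$ and $a$,*
$$\mathbb E\int1\{(h_{2\tau},b)\text{ is not good}\}\,J_{0,2\tau}(a,db)=o(1).$$

**Proof.** Let $D_1=\log^2(1/\tau)$. By Lemma 8, $h_\tau$ is $D_1$-convex at every point of the grid $r\mathbb Z\cap[0,1]$, except with probability $C\tau^{-1}e^{-cD_1}$.

Condition on the noise up to time $\tau$, assume this event, and fix $a'\in[0,1]$. By Lemma 9, $J_{\tau,2\tau}(a',\cdot)$ has expected mass at most $Ce^{-cD_1}$ outside an interval of length $CD_1r$ determined by $(h_\tau,a')$. By Lemma 8, except with probability $CD_1e^{-cD}$, the function $h_{2\tau}$ is $D$-convex at all grid points within $r$ of that interval and is $12D$-convex at $0$ and $1$.

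All three errors are $o(1)$. Integrate against $J_{0,\tau}(a,da')$ and use (2.5). ∎

### 6.2 Merging

**Lemma 11.** *Let $(h_0,a)$ be good. There is a deterministic $g$, supported in $[0,\tau]\times[0,1]$, with $\|g\|_{L^2}^2\le CD^3$, such that*
$$\mathbb E^g\|J_{0,\tau}(a,\cdot)-J_{s,\tau}(b,\cdot)\|_{TV}=o(1)$$
*uniformly over $0<s\le\tau^{10}$ and $b\in[0,1]$ with $|b-a|\le\tau^2/2$.*

**Proof.** Let $I=[a-\tau^2,a+\tau^2]\cap[0,1]$ and $\psi_z(y)=h_0(y)-(z-y)^2/(4\tau)$.

*Step 1: competing intervals.* We find $z_0\in[0,1]$ with the following properties. If $z_0<1$, there is an interval $I_+\subset[0,1]$ to the right of $a$. If $z_0>0$, there is an interval $I_-\subset[0,1]$ to its left. These intervals have length at least $r$, their points lie at distance between $2Dr$ and $120Dr$ from $a$, and
$$\max_I\psi_{z_0}\le\min_{I_\pm}\psi_{z_0}+CD^2\epsilon.\tag{6.3}$$

Suppose $a\in[11Dr,1-11Dr]$. Let $x_0$ and $q$ come from $D$-convexity, and take $I_\pm=x_0\pm[9Dr,10Dr]$. Both inequalities (6.3) hold with $z'=x_0-2q\tau$ in place of $z_0$. Let $z_0$ be the point of $[0,1]$ nearest to $z'$. If $z_0<1$, then $z_0\ge z'$, so $\psi_{z_0}-\psi_{z'}$ is nondecreasing and the inequality for $I_+$ persists. Likewise the inequality for $I_-$ persists if $z_0>0$.

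If $a<11Dr$, take $z_0=0$ and $I_+=[108Dr,120Dr]$. Since $h_0$ is even, averaging the $12D$-convexity inequality at $0$ with its mirror image shows that it holds with $q=0$. This gives (6.3). The case $a>1-11Dr$ is symmetric.

*Step 2: all polymers avoid $I$.* Let $f_z$ be the density of $\gamma_0$ under $\mathsf P_{\tau,z}$. Use (3.2) at $(a,z_0)$, on the event $X\le D$. With (6.3), it shows that with probability $1-o(1)$,
$$\nu\log\frac{f_{z_0}(y)}{f_{z_0}(y')}\le C_2D^2\epsilon\qquad(y\in I,\ y'\in I_\pm),\tag{6.4}$$
where $C_2\ge1$ is absolute.

If $\tau\le\nu$, then $\epsilon=\nu$, and we take $g=0$.

If $\tau>\nu$, then $r=\epsilon=\tau$, and we take $g$ from Lemma 4(ii), with $y_0=a$ and
$$V_s(x)=\lambda\min\{|x-\ell_{a,z_0}(s)|,\,D\tau\},\qquad\lambda=4C_2D,\qquad\delta=\frac\tau{64C_2}.$$
Then $\|g\|_{L^2}^2\le2D\tau\lambda^2/\delta\le CD^3$. We have $U(\ell_{y,z_0})\le\lambda\tau^2$ for $y\in I$, and $U(\ell_{y',z_0})=4C_2D^2\tau$ for $y'\in I_\pm$. At these points the error in Lemma 4(ii) is at most $C_2D^2\tau+C\Xi D\tau$. So after the shift, the left side of (6.4) is at most
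$$-C_2D^2\tau+\lambda\tau^2+C\Xi D\tau,$$
which is negative with probability $1-o(1)$.

In both cases, with probability $1-o(1)$, the shifted densities satisfy $f^g_{z_0}(y)\le e^{C_2D^2}f^g_{z_0}(y')$. By (TP1), this inequality persists for $z\ge z_0$ when $y'\in I_+$, and for $z\le z_0$ when $y'\in I_-$. Every $z\in[0,1]$ is covered. Since $|I|/|I_\pm|\le2\tau$ and $\tau e^{C_2D^2}\to0$,
$$\mathbb E^g\sup_z\mathsf P_{\tau,z}(\gamma_0\in I)=o(1).\tag{6.5}$$

*Step 3: polymers barely move by time $s$.* We have $|\ell_{y,z}(s)-y|\le\tau^9\le\tau^2/4$. Also $0\le U\le1$, so the shift increases path probabilities by a factor at most $e^{1/\nu}$. Chebyshev's inequality and Lemma 4(i), with exponent $\tau^2/(16s)$, give
$$\sup_z\mathsf P^g_{\tau,z}\big(|\gamma_s-\gamma_0|>\tau^2/2\big)\le\exp\Big(\frac1\nu\Big[1+3\,\Xi_s\,s^{-1/2}-\frac{\tau^4}{128s}\Big]\Big).\tag{6.6}$$
Since $\tau^4/s\ge\tau^{-1}s^{-1/2}$, the left side has expectation $o(1)$.

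*Step 4: conclusion.* The measure $J_{0,\tau}(a,\cdot)-J_{s,\tau}(b,\cdot)$ is the Stieltjes measure of
$$H(z)=\mathsf P_{\tau,z}(\gamma_0>a)-\mathsf P_{\tau,z}(\gamma_s>b)=\mathsf E_{\tau,z}f(\gamma_s),$$
where $f(x)=\mathsf P_{s,x}(\gamma_0>a)-1_{x>b}$. By (TP2), $\operatorname{var}H\le6\sup|H|$. The events $\{\gamma_0>a\}$ and $\{\gamma_s>b\}$ can differ only if $\gamma_0\in I$ or $|\gamma_s-\gamma_0|>\tau^2/2$. Now apply (6.5) and (6.6). ∎

### 6.3 Proof of Proposition 7

Smooth cylindrical functions determine the total variation norm. So we may assume $\|\varphi\|_\infty\le1$ and
$$\varphi(u)=F\big((u,e_1),\dots,(u,e_n)\big),$$
with $F\in C_b^1$ and $e_j(x)=\sqrt2\sin(j\pi x)$. For any continuous $h$ we interpret $(u,e_j)$ as $-(h,e_j')$. Write $\nabla\varphi(u)=\sum_j(\partial_jF)\,e_j$, and define
$$\Psi_T(h_0,a)=\mathbb E\int\nabla\varphi(u_T)(z)\,J_{0,T}(a,dz),\qquad N(T)=\sup_{h_0,a}|\Psi_T(h_0,a)|<\infty.$$
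By (2.6), $|P_T\varphi(u)-P_T\varphi(v)|\le N(T)\|u-v\|_{L^1}$. By (2.5),
$$\Psi_{T+t}(h_0,a)=\mathbb E\int\Psi_T(h_t,b)\,J_{0,t}(a,db).\tag{6.7}$$
In particular, $N$ is nonincreasing.

**Claim.** For all $\tau$ below an absolute constant and all $T\ge0$,
$$N(T)\ge\tau^{-7}\quad\Longrightarrow\quad N(T+3\tau)\le(1-\sqrt\tau)\,N(T).\tag{6.8}$$

Write $N=N(T)$. Fix a good pair $(h_0,a)$, and take $g$ from Lemma 11. Put
$$Y(s,b)=\int\Psi_T(h_\tau,z)\,J_{s,\tau}(b,dz),$$
so that $|Y|\le N$. Let $A\subset[0,1]$ be an interval of length $\tau^2/2$ containing $a$. Let $k$ be the uniform probability density on $(0,\tau^{10})\times A$, so that $\|k\|_{L^2}=\sqrt2\,\tau^{-6}$.

Under the shift $g+\theta k$, for $t\ge\tau$,
$$\partial_\theta h_t(z)=\iint k(s,b)\,\mathsf P_{t,z}(\gamma_s>b)\,db\,ds.$$
Together with (2.5) and the Markov property at time $\tau$, this gives
$$\frac d{d\theta}\Big|_{\theta=0}\mathbb E^{g+\theta k}\varphi(u_{T+\tau})=\iint k(s,b)\,\mathbb E^gY(s,b)\,db\,ds.$$
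By the Cameron–Martin formula, the left side equals $\mathbb E[\varphi(u^g_{T+\tau})W(k)]$. Its modulus is therefore at most $\|k\|_{L^2}\le N/4$. By Lemma 11, $\mathbb E^g|Y(0,a)-Y(s,b)|\le N/4$ on the support of $k$. Hence
$$|\mathbb E^gY(0,a)|\le N/2.$$

The variables $\zeta_\pm=(N\pm Y(0,a))/(2N)$ take values in $[0,1]$ and satisfy $\mathbb E^g\zeta_\pm\ge1/4$. By (4.1), $\mathbb E\zeta_\pm\ge\frac1{16}e^{-CD^3}$, which exceeds $\sqrt\tau$ for small $\tau$. Thus every good pair satisfies
$$|\Psi_{T+\tau}(h_0,a)|=|\mathbb EY(0,a)|\le(1-2\sqrt\tau)\,N.$$
All other pairs satisfy $|\Psi_{T+\tau}|\le N$. Apply (6.7) over a time $2\tau$, together with Lemma 10. We get
$$N(T+3\tau)\le(1-2\sqrt\tau)N+2\sqrt\tau\,N\cdot o(1),$$
which proves (6.8).

**Iteration over scales.** While $N\in(2^{7j},2^{7(j+1)}]$, apply (6.8) with $\tau=2^{-j}$. After at most $6\cdot2^{j/2}$ applications, $N\le2^{7j}$. This takes time at most $18\cdot2^{-j/2}$.

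Choose an absolute $j_0$ such that (6.8) holds for $\tau\le2^{-j_0}$ and $\sum_{j\ge j_0}18\cdot2^{-j/2}\le1$. Whatever the finite value of $N(0)$, we obtain $N(1)\le2^{7j_0}$. ∎

## 7. End of the proof of Theorem 1

For $t\ge1$, Proposition 7 and the Markov property give
$$|P_t\varphi(u_0)-P_t\varphi(v_0)|\le C\|\varphi\|_\infty\,\mathbb E\min\{1,\|u_{t-1}-v_{t-1}\|_{L^1}\}.$$
By (5.1), the expectation is at most $Ce^{-ct}\|u_0-v_0\|_{L^1}$. It is also at most $Ce^{-ct}$, by part (c) when $t\ge2$ and trivially when $t\le2$. This proves (b).

Integrating (b) in $v$ against $\mu_\nu$ gives the upper bound in (a) for $t\ge1$; for $t\le1$ it is trivial. The lower bound in (a) and part (c) were proved in Section 5. ∎
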